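\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{quest*}{Question}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\title[Area-preserving PL homeomorphisms]{Area-preserving PL homeomorphisms of surfaces and the Calabi invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Piecewise linear homeomorphisms, Calabi invariant, simple groups, scissors congruence}

\begin{document}
\begin{abstract}
Banyaga proved that the Hamiltonian diffeomorphisms of a closed surface form a simple group, and that on an open surface the kernel of the Calabi homomorphism is simple. For area-preserving homeomorphisms, simplicity is known to fail. We settle the piecewise linear case by proving Banyaga's theorem for PL homeomorphisms of every oriented surface. In particular, the PL homeomorphisms of the $2$-sphere that preserve area and orientation form a simple group. In dimensions at least $3$, we show that the compactly supported PL group of an open ball and its volume-preserving subgroup have the same abelianization.
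\end{abstract}
\maketitle

\section{Introduction}
Calabi introduced a real-valued homomorphism on the compactly supported Hamiltonian diffeomorphisms of an exact symplectic manifold (\cite{Cal}). Banyaga proved that its kernel is simple, and that on a closed manifold the whole Hamiltonian group is simple (\cite{Ban}). His proof, like Thurston's for volume-preserving diffeomorphisms, rests on KAM theory on the torus. For measure-preserving homeomorphisms, Fathi proved that the kernel of the mass flow is simple in dimensions at least $3$, and he asked about surfaces (\cite{Fat}). There it is not simple. This was shown for the disc by Cristofaro-Gardiner, Humili\`ere and Seyfaddini (\cite{CHS}), and in all genera by the same authors with Mak and Smith (\cite{CHMSS}).

So on surfaces the answer depends on the regularity. In the piecewise linear (PL) category, neither KAM theory nor infinite constructions are available. Even without an area form, the simplicity question that Epstein raised in 1970 (\cite{Eps}) was answered for surfaces only in 2022, by Nariman (\cite{Nar}). In the area-preserving case, Greenberg attached relations in $K_2$ to compactly supported PL maps of the plane (\cite{Gre98}), and Calegari and Rolfsen constructed an infinite dimensional space of quasimorphisms (\cite{CR}). To our knowledge, the following has remained open for every surface.

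\begin{quest*}
Does Banyaga's theorem hold for area-preserving PL homeomorphisms, or do they carry further abelian invariants?
\end{quest*}

All manifolds below are PL, connected, oriented and of dimension $n\geq 2$. All embeddings preserve orientation. A \emph{volume} (an \emph{area} if $n=2$) is a measure that is \emph{uniform}, that is, a positive multiple of Lebesgue measure, on each $n$-simplex of some triangulation. We write $\PL_c(M)$ for the discrete group of compactly supported PL homeomorphisms of a manifold without boundary, and $\PL_c(M,\mu)$ for the subgroup preserving a volume $\mu$. Flux and the Calabi homomorphism $\Cal$ are defined as in the smooth case, and we recall them in \S\ref{prelim}. Our main theorem is the following.

\begin{thm}\label{main}
Let $U$ be the interior of a PL $n$-ball with a volume $\mu$.
\begin{enumerate}
\item If $n=2$, then $\Cal$ induces an isomorphism $H_1(\PL_c(U,\mu);\bZ)\cong\bR$.
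\item If $n\geq3$, then $H_1(\PL_c(U,\mu);\bZ)\to H_1(\PL_c(U);\bZ)$ is an isomorphism.
\end{enumerate}
\end{thm}

Part (2) is a reduction. It says that a volume adds nothing to Epstein's perfectness problem in dimensions at least $3$. We do not decide that problem here.

We use the perfectness theorem of \cite{Nar}, which is proved without exhibiting any commutators. There, Greenberg's model (\cite{Gre92}) builds the local classifying space out of linear groups. Its low degree homology is killed by computations with those groups, and a Mather--Thurston theorem leads back to homeomorphisms. We have no such theorem in the presence of an area, so we pass between local and global by hand, in degree one. We try to extend a character of $\PL_c(U,\mu)$ to all PL maps, and we show that the obstructions live on collars and on affine simplices. They thus become functions of a few real variables. One of them is the Calabi invariant. The others are removed by two plane figures and by the scaling trick of Quillen and Nesterenko--Suslin (\cite{NS}), which also enters \cite{Nar}. Nariman's theorem then shows that the extended character is trivial.

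\subsection{Applications}
Let $\Sigma$ be a surface without boundary, with an area $\mu$. Let $\Ham(\Sigma)\subset\PL_c(\Sigma,\mu)$ consist of the maps joined to the identity by a compactly supported PL isotopy of zero flux. The intermediate maps need not preserve area. The next theorem answers the question above.

\begin{thm}\label{simple}
If $\Sigma$ is closed, then $\Ham(\Sigma)$ is simple. If $\Sigma$ is open, then $\Cal\colon\Ham(\Sigma)\to\bR$ is onto and its kernel is simple.
\end{thm}

On the sphere and on the plane the flux vanishes. There, every orientation-preserving, compactly supported PL homeomorphism is isotopic to the identity. So we obtain the following.

\begin{cor}
The group of PL homeomorphisms of $S^2$ that preserve area and orientation is simple. The commutator subgroup of $\PL_c(\bR^2,dx\,dy)$ is simple, and it equals the kernel of $\Cal$.
\end{cor}

\section{What a character can see of the area}
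For compact $M$, let $P(M)$ be the group of PL homeomorphisms that fix $\partial M$ pointwise, and let $P(M,\mu)$ be the subgroup preserving $\mu$. An \emph{isomorphism} of manifolds with volumes is an orientation- and volume-preserving PL homeomorphism. We use the following known results.
\begin{itemize}
\item[(A)] The group $\PL_c(\bR^2)$ is perfect (\cite{Nar}), and so is $\PL_c(\bR)$ (\cite{Eps}).
\item[(B)] Any two dissections of an $n$-simplex into finitely many $n$-simplices with disjoint interiors are related by a sequence of cuts and inverse cuts (\cite{LR}). A \emph{cut} divides one simplex in two by a hyperplane through a face of codimension $2$.
\item[(C)] Two embeddings of a ball, or of two disjoint balls, in the interior of a manifold differ by a compactly supported ambient isotopy (the disc theorem, \cite[Chapter 3]{RS}).
\item[(D)] The group $\pi_0P(S^{n-1}\times[0,1])$ is infinite cyclic for $n=2$ and finite for $n\geq3$. Indeed, the Alexander trick identifies it with $\pi_1\PL_n$, which is $\bZ/2$ for $n\geq 3$ (\cite{KL}, \cite[Essay V]{KS}).
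\end{itemize}

\subsection{Flux, fragmentation and the Calabi invariant}\label{prelim}
We first recall the PL form of Moser's lemma (compare \cite{HP}). Following Epstein, a \emph{glide} is a map supported in a ball $S^{n-2}\star[0,1]$ and induced by an element of $P([0,1])$.

\begin{lem}\label{moser}
Let $\mu,\nu$ be volumes on a compact $M$ with the same total. There is an isomorphism $(M,\mu)\to(M,\nu)$ in $P(M)$ that is a product of glides. In particular, it is isotopic to the identity rel $\partial M$.
\end{lem}
\begin{proof}
Triangulate $M$ so that both volumes are uniform on all simplices. Two simplices with a common facet $F$ form a ball $\partial F\star[0,1]$. A glide with one break point, at $F$, moves any admissible amount of volume across $F$ and keeps the volume uniform on both simplices. We call it a \emph{transfer} across $F$. The dual graph is connected and the set of positive weights is convex, so finitely many transfers suffice.
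\end{proof}

Let $(f_t)$ be a PL isotopy rel $\partial M$ from the identity to an element of $P(M,\mu)$. The signed volume swept out by $(n-1)$-chains is a cocycle. Its class in $H^{n-1}(M,\partial M;\bR)$ is the \emph{flux} of the isotopy. The next lemma adapts the fragmentation arguments of Thurston and Fathi (\cite{Fat}).

\begin{lem}\label{frag}
Let $M$ be compact and $\delta>0$. If $f\in P(M,\mu)$ is the end of an isotopy of zero flux, then $f$ is a product of elements of $P(M,\mu)$ supported in balls of volume less than $\delta$.
\end{lem}
\begin{proof}
The $f_t$ are uniformly bi-Lipschitz, and they are Lipschitz in $t$. So for PL functions $\phi\colon M\to[0,1]$ with small Lipschitz constant, the maps $f_\phi(x)=f_{\phi(x)}(x)$ are uniformly bi-Lipschitz elements of $P(M)$. Choose a triangulation $T_0$ whose vertex stars have volume less than $\delta$ for all the volumes $f_\phi^*\mu$. Below, \emph{star} means a vertex star of $T_0$.

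Raise $\phi$ from $\phi_0=0$ to $\phi_k=1$ by adding small multiples of the hat functions of the vertices, in cyclic order. Put $\mu_j=f_{\phi_j}^*\mu$. Then $g_j=f_{\phi_j}^{-1}f_{\phi_{j-1}}$ is an isomorphism $(M,\mu_{j-1})\to(M,\mu_j)$ supported in a star $E_j$, and $g_k\cdots g_1=f^{-1}$.

Subdivide $T_0$ to a triangulation $T$ on which all $\mu_j$ are uniform, and regard such volumes as $n$-cochains. Let $\xi_j$ be the $(n-1)$-cochain of volumes swept out between the graphs of $0$ and $\phi_j$. With suitable signs, $\mu_j=\mu+d\xi_j$. The cochain $\xi_j-\xi_{j-1}$ is supported on interior facets of $E_j$, and $\xi_k$ represents the flux.

Let $\Xi$ be the set of cochains $\xi$ vanishing on $\partial M$ for which $\mu+d\xi$ is positive and gives each star volume less than $\delta$. This set is open and convex. A step in $\Xi$ parallel to a coordinate axis determines a transfer. So a staircase path from $\xi$ to $\xi'$ determines an isomorphism $(M,\mu+d\xi)\to(M,\mu+d\xi')$.

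Call an automorphism \emph{negligible} if it is a product of automorphisms supported in balls of volume less than $\delta$. This notion is invariant under conjugation by isomorphisms. Closed staircase paths are generated by loops on a coordinate line and by coordinate rectangles. A loop on a line gives a map supported in a star. For a rectangle, if the two facets lie on no common simplex, then the transfers commute. Otherwise the facets share a vertex, and the resulting map is supported in a star. So modulo negligible maps, the isomorphism depends only on $\xi$ and $\xi'$.

We can join $\xi_{j-1}$ to $\xi_j$ by transfers inside $E_j$, so this step agrees with $g_j$ modulo negligible maps. Hence the path from $0$ to $\xi_k$ gives $f^{-1}$. On the other hand, $\xi_k=d\eta$ with $\eta$ vanishing on $\partial M$. Building $\eta$ one face at a time joins $0$ to $\xi_k$ by steps that keep the volume equal to $\mu$. Each of these steps is realized inside a star. So $f$ is negligible.
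\end{proof}

Let $\Sigma$ be an open surface with area form $\omega$, and choose a piecewise polynomial primitive $\alpha$ of $\omega$. For $f\in\Ham(\Sigma)$, the class of $f^*\alpha-\alpha$ in $H^1_c(\Sigma;\bR)$ is the flux, up to sign. So $f^*\alpha-\alpha=dw$ for a unique compactly supported $w$. We put
\[
\Cal(f)=\tfrac12\int_\Sigma w\,\omega .
\]
This is a homomorphism. If $f$ is supported in a disc, changing $\alpha$ changes $w$ by a function $k\circ f-k$, whose integral is zero. By Lemma \ref{frag}, $\Cal$ is therefore independent of $\alpha$, and it is compatible with inclusions of open surfaces.

Consider an annulus $\bR/\bZ\times[0,h]$ in $\Sigma$ with $\omega=dr\wedge dx$. By Lemma \ref{moser}, every PL annulus has such coordinates. A PL function $p$ on $[0,h]$ that vanishes at both ends defines the \emph{shear} $s_p(x,r)=(x+p(r),r)$. Its flux is dual to $\pm\int p$ times the core curve.

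Suppose the circle $r=0$ bounds a compact subsurface of area $a$ on the side away from the annulus. Take $\alpha=(a+r)\,dx$ on the annulus. Then $dw=(a+r)p'(r)\,dr$ there, and $w=\int p$ on the subsurface. Integration by parts gives
\begin{equation}\label{calshear}
\Cal(s_p)=\int_0^h(a+r)\,p(r)\,dr .
\end{equation}
In particular, $\Cal$ is onto.

\subsection{Extending characters and the abelianization}
By Lemma \ref{moser} and rescaling, we may take $U$ to be the interior of a simplex with its uniform volume $\vol$ of total $1$. Put $A=\bQ/\bZ$. Theorem \ref{main} will follow from the next statement.

\begin{thm}\label{ext}
Let $\theta\colon\PL_c(U,\vol)\to A$ be a homomorphism. If $n=2$, we may subtract from $\theta$ a homomorphism of the form $\ell\circ\Cal$, with $\ell\colon\bR\to A$ additive. After this, for every $n$-simplex $\Delta\subset U$, the restriction of $\theta$ to $P(\Delta,\vol)$ extends to a homomorphism $P(\Delta)\to A$.
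\end{thm}

The proof takes several lemmas. A ball $(E,\mu)$ of volume less than $1$ embeds in $(U,\vol)$. By (C) and Lemma \ref{moser}, the embedding is unique up to $\PL_c(U,\vol)$. So $\theta$ induces homomorphisms
\[
\theta_\mu\colon P(E,\mu)\to A
\]
that are compatible with isomorphisms and inclusions of balls.

Fix a simplex $\Delta$. Give $S=\partial\Delta$ the $(n-1)$-volume of total $1$ that is uniform on the facets and symmetric. For $n=2$ we identify $S$ with $\bR/\bZ$. Put
\[
\hat\Delta=\Delta\cup\bigl(S\times[0,\infty)\bigr),\qquad \Delta_h=\Delta\cup\bigl(S\times[0,h]\bigr).
\]
Let $\cM$ be the set of volumes $\mu$ on $\Delta$ with total $|\mu|<1$. We extend each of them to the collar by the product volume. Let $u_a\in\cM$ be the uniform volume of total $a$.

Let $\varphi$ be a volume-preserving element of $P(S\times[0,h])$, extended by the identity, and suppose $|\mu|+h<1$. Then $\theta_\mu(\varphi)$ depends on $\mu$ only through $a=|\mu|$, because the maps of Lemma \ref{moser} on $\Delta$ commute with $\varphi$. We denote it by $\theta_a(\varphi)$.

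\begin{lem}\label{collar}
After a correction by some $\ell\circ\Cal$ when $n=2$, the value $\theta_a(\varphi)$ is independent of $a$ whenever $\varphi$ is isotopic to the identity in $P(S\times[0,h])$.
\end{lem}
\begin{proof}
The homomorphism $\theta_{a'}-\theta_a$ vanishes on maps supported in a ball in the collar. By Lemma \ref{frag}, it vanishes on all $\varphi$ of zero flux. For $n\geq3$ we are done, since then $H^{n-1}(S\times[0,h],\partial;\bR)=0$.

Let $n=2$. Every flux is realized by a shear, in as thin a collar as we like. So it suffices to treat $\theta_{a'}(s_p)-\theta_a(s_p)$, which depends on $p$ only through $\int p$. Write $p^d(r)=p(r-d)$, extending functions by zero to $r<0$. Absorbing $S\times[0,d]$ into $\Delta$ shows that
\[
\theta_a(s_{p^d})=\theta_{a+d}(s_p).
\]
Hence the difference is a function $B(a'-a,\int p)$, additive in each variable. Moreover,
\[
\theta_a(s_{p^d-p})=B\Bigl(d,\int p\Bigr).
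\]
Let $q$ be a PL function that rises from $q(0)=0$ to a value $c$ on a short interval and is constant afterwards. For small $b>0$, put $p_b=q-q^b$, so that $\int p_b=bc$. Since
\[
(p_b)^d-p_b=(p_d)^b-p_d,
\]
we get $B(d,bc)=B(b,dc)$ for all small $b,d>0$ and all $c$. Fix $b$ and put $\ell(x)=B(b,x/b)$. Then $B(x,y)=\ell(xy)$. By \eqref{calshear}, the function $B$ of $\theta-\ell\circ\Cal$ is zero.
\end{proof}

From now on $\theta$ is corrected in this way. For $\mu,\nu\in\cM$, an \emph{arrow} $\mu\to\nu$ is an isomorphism $(\hat\Delta,\mu)\to(\hat\Delta,\nu)$ that translates the collar coordinate outside some $\Delta_h$ with $|\mu|+h<1$. The arrows form a groupoid, which is connected by Lemma \ref{moser}.

Fix $\mu_0\in\cM$ and arrows $k_\mu\colon\mu_0\to\mu$, and put
\[
\Theta(g\colon\mu\to\nu)=\theta_{\mu_0}(k_\nu^{-1}gk_\mu).
\]
Then $\Theta$ is additive under composition, and it agrees with $\theta_\mu$ on arrows $\mu\to\mu$. Each $f\in P(\Delta)$, extended by the identity, is an arrow $f^*\mu\to\mu$ for every $\mu$. Our aim is to remove the dependence of its value on $\mu$.

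A \emph{framing} of a PL embedding $e\colon\Delta\to\Delta$ is an isotopy class of extensions to homeomorphisms $\hat e$ of $\hat\Delta$ that translate the collar near infinity. By (C), framings exist and form a torsor under the group in (D). Framed embeddings can be composed. Elements of $P(\Delta)$ are framed by the identity of the collar.

Let $e$ be framed, and suppose that $\mu,\mu'\in\cM$ agree outside $e(\Delta)$. Apply Lemma \ref{moser} to the closure of $\Delta_h\setminus e(\Delta)$ for small $h>0$. This gives a representative $\hat e$ that is an arrow both $e^*\mu\to\mu$ and $e^*\mu'\to\mu'$. Define
\[
J_e(\mu,\mu')=\Theta(\hat e\colon e^*\mu'\to\mu')-\Theta(\hat e\colon e^*\mu\to\mu).
\]
Two such representatives differ by a map $\varphi$ as in Lemma \ref{collar}, so $J_e$ is well defined. Whenever the left-hand sides are defined, we have
\begin{align}
J_e(\mu,\mu')+J_e(\mu',\mu'')&=J_e(\mu,\mu''),\label{add}\\
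J_{ee'}(\mu,\mu')&=J_e(\mu,\mu')+J_{e'}(e^*\mu,e^*\mu').\label{chain}
\end{align}

The framed affine symmetries of $\Delta$ form a group, which is finite for $n\geq3$ by (D). For $n=2$, a framing of an affine embedding is the same as a lift of its linear part to the universal cover of $\mathrm{GL}_2^+(\bR)$. The framed symmetries then form an infinite cyclic group, generated by a rotation $\varrho$ through one third of a turn.

\begin{lem}\label{sym}
For each framed symmetry $\sigma$ there is an additive $\rho_\sigma\colon\bR\to A$ with $J_\sigma(u_a,u_{a'})=\rho_\sigma(a'-a)$. The map $\sigma\mapsto\rho_\sigma$ is a homomorphism, and it is zero if $n\geq3$.
\end{lem}
\begin{proof}
Choose a volume-preserving $\hat\sigma$ that is the identity outside a thin collar. Let $\hat\sigma^d$ act on $\Delta_d$ by $\sigma$, and beyond $\Delta_d$ by the shift of $\hat\sigma$.

There is an equivariant isomorphism $(\Delta_d,u_a)\to(\Delta,u_{a+d})$ that matches the boundaries. To see this, apply Lemma \ref{moser} in one barycentric chamber and extend by symmetry. Hence
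\[
J_\sigma(u_a,u_{a+d})=\theta_{u_a}(\hat\sigma^d)-\theta_{u_a}(\hat\sigma)=\theta_a(\hat\sigma^d\hat\sigma^{-1}).
\]
The map $\hat\sigma^d\hat\sigma^{-1}$ is supported in the collar. Letting $d$ go to $0$ gives an isotopy from it to the identity. By Lemma \ref{collar}, the right-hand side does not depend on $a$.

Additivity follows from \eqref{add}, and the homomorphism property from \eqref{chain}. Finally, $\mathrm{Hom}(\bR,A)$ is torsion free, so a finite group maps to it trivially.
\end{proof}

We next compare changes of volume in two different places. Let $e_1,e_2$ be framed embeddings whose images $E_1,E_2$ have disjoint interiors. A \emph{square} consists of four volumes $\mu_{ij}\in\cM$, with $i,j\in\{0,1\}$, that depend only on $i$ on $E_1$, depend only on $j$ on $E_2$, and agree elsewhere. Put $\epsilon_1=|\mu_{10}|-|\mu_{00}|$ and $\epsilon_2=|\mu_{01}|-|\mu_{00}|$. The \emph{defect} of the square is
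\[
J_{e_1}(\mu_{00},\mu_{10})+J_{e_2}(\mu_{10},\mu_{11})-J_{e_2}(\mu_{00},\mu_{01})-J_{e_1}(\mu_{01},\mu_{11}).
\]

\begin{lem}\label{curv}
There is an antisymmetric bi-additive map $C\colon\bR\times\bR\to A$ such that every square has defect $C(\epsilon_1,\epsilon_2)$.
\end{lem}
\begin{proof}
By \eqref{add}, defects add when squares are placed side by side. By \eqref{add} and \eqref{chain}, the defect is unchanged by two operations. The first replaces $e_i$ by some $e_ie'$ whose image still contains the change of volume. The second pulls the square back along a framed embedding whose image contains $E_1\cup E_2$.

Suppose first that $\epsilon_1=0$. Lemma \ref{moser} gives $f'\in P(\Delta)$ such that $f=e_1f'e_1^{-1}$, extended by the identity, satisfies $f^*\mu_{1j}=\mu_{0j}$. From $f\hat e_1=\hat e_1f'$ we get
\[
J_{e_1}(\mu_{0j},\mu_{1j})=\Theta(f\colon\mu_{0j}\to\mu_{1j})-\Theta(f'),
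\]
and the last term does not depend on $j$. So the two $e_1$ terms of the defect sum to $-J_f(\mu_{10},\mu_{11})$. The map $f$ is isotopic to the identity inside $E_1$, so $fe_2=e_2$ as framed embeddings. By \eqref{chain}, the two $e_2$ terms sum to $J_f(\mu_{10},\mu_{11})$. So the defect vanishes, and likewise if $\epsilon_2=0$.

We may therefore redistribute the volumes inside $E_1$ and $E_2$, keeping their totals. Let $\epsilon_1,\epsilon_2>0$, and let $\eta>0$ be small. We can arrange that the $i$-th change takes place in a parametrized ball $E_i'$ in the interior of $E_i$, where it goes from $u_\eta$ to $u_{\eta+\epsilon_i}$.

Join $E_1'$ to $E_2'$ by an arc, and thicken the union to a ball in which the complement of $E_1'\cup E_2'$ has volume $\eta$. Pull the square back to this ball. By (C) and Lemma \ref{moser}, the result is determined up to $P(\Delta)$ by $\eta$, $\epsilon_1$ and $\epsilon_2$. Any two squares admit a common $\eta$, so the defect depends only on $(\epsilon_1,\epsilon_2)$.

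This function is bi-additive where it is defined, so it extends to $\bR\times\bR$. Exchanging $e_1$ and $e_2$ changes its sign.
\end{proof}

We now add to $J_e(\mu,\mu')$ the term
\[
C\Bigl(\tfrac12(|\mu'|-|\mu|),\ \mu(\Delta\setminus e(\Delta))\Bigr),
\]
and we keep the notation $J_e$. The identities \eqref{add} and \eqref{chain} still hold, and $J_e$ is unchanged when $e$ is onto. The defect of a square changes by
\[
C(\epsilon_2/2,\epsilon_1)-C(\epsilon_1/2,\epsilon_2)=-C(\epsilon_1,\epsilon_2).
\]
So all defects now vanish.

A \emph{dissection} $\cD$ is a finite set of framed affine embeddings, its \emph{pieces}, whose images cover $\Delta$ and have disjoint interiors. Let $\mu'\leq\mu$ be volumes in $\cM$ that are uniform on each piece. Change $\mu$ to $\mu'$ one piece at a time, and let $J_\cD(\mu,\mu')$ be the sum of the corresponding terms $J_e$. Since defects vanish, this sum does not depend on the order, and it satisfies \eqref{add}. By \eqref{chain}, subdividing a piece $e$ according to a dissection $\cD'$ adds $J_{\cD'}(e^*\mu,e^*\mu')$.

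Fix an oriented edge of $\Delta$, the \emph{base}. For $n=2$ we orient it counterclockwise. Dividing the base in the ratio $x:y$ cuts $\Delta$ in two. Parametrize the two pieces by the affine maps that fix the other vertices and preserve the direction of the base. Such maps form a convex monoid, so straight paths to the identity frame them compatibly with composition. Call this dissection $\cD_{x:y}$.

For $x+y<1$ and $0<\lambda\leq1$, put
\[
\gamma_\lambda(x,y)=J_{\cD_{x:y}}(u_{x+y},u_{\lambda(x+y)}).
\]
Cutting into three pieces in two ways, and changing the volume in two stages, we find
\begin{align}
\gamma_\lambda(x,y)+\gamma_\lambda(x+y,z)&=\gamma_\lambda(y,z)+\gamma_\lambda(x,y+z),\label{coc}\\
\gamma_{\lambda\lambda'}(x,y)&=\gamma_\lambda(x,y)+\gamma_{\lambda'}(\lambda x,\lambda y).\label{scale}
\end{align}
Equation \eqref{coc} is familiar from Hilbert's third problem (compare \cite{JKT}).

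\begin{lem}\label{cocycle}
For each $\lambda$ there are a function $\psi_\lambda\colon(0,1)\to A$ and an alternating bi-additive map $\Lambda\colon\bR\times\bR\to A$ with
\[
\gamma_\lambda(x,y)=\psi_\lambda(x+y)-\psi_\lambda(x)-\psi_\lambda(y)+\Lambda(x,y).
\]
\end{lem}
\begin{proof}
We first extend $\gamma=\gamma_\lambda$ to all $x,y>0$. Take a copy of $A$ for each subdivision of $[0,x]$ into intervals of length less than $1$. When an interval is cut into lengths $p$ and $q$, identify the two copies by subtracting $\gamma(p,q)$. By \eqref{coc} these identifications are consistent, so they define an $A$-torsor $L_x$.

Concatenation makes the union of the $L_x$ a central extension of the semigroup $\bR_{>0}$ by $A$. Choose a section that is the tautological one on $(0,1)$. Its cocycle extends $\gamma$.

The commutator $\kappa(x,y)=\gamma(x,y)-\gamma(y,x)$ is bi-additive and alternating. Put $\Lambda(x,y)=\kappa(x/2,y)$. Then $\gamma-\Lambda$ is symmetric, so it defines a commutative cancellative semigroup. The group of fractions is an abelian extension of $\bR$ by $A$. It splits because $A$ is divisible, and a splitting gives $\psi_\lambda$.
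\end{proof}

Fix $\lambda$ and $a\in(0,1)$. Let $a_e$ denote the $u_a$-volume of a piece $e$, and put
\[
V(\cD)=J_\cD(u_a,u_{\lambda a})+\sum_{e\in\cD}\psi_\lambda(a_e).
\]

\begin{lem}\label{diss}
We have $\Lambda=0$, and $V(\cD)=\psi_\lambda(a)$ for every dissection $\cD$. In particular, $V$ does not depend on the parametrizations or framings of the pieces.
\end{lem}
\begin{proof}
Two moves affect $V$ as follows. Cutting a piece through its base into volumes $x$ and $y$, in this order, adds $\Lambda(x,y)$. \emph{Turning} a piece, that is, replacing $e$ by $e\sigma$ for a framed symmetry $\sigma$, adds $\rho_\sigma((\lambda-1)a_e)$. By (B), it is enough to show that both quantities vanish.

Let $n\geq3$. Turning has no effect by Lemma \ref{sym}. An even permutation of the vertices reverses the base, so $\Lambda$ is symmetric. Since it is also alternating and $\bR$ is divisible, it is zero.

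Let $n=2$, and put $\rho(x)=\rho_\varrho((\lambda-1)x)$. Turning a piece by $\varrho^k$ adds $k\rho(a_e)$ and moves its base $k$ steps around its boundary. Let $v_0,v_1,v_2$ be the vertices of $\Delta$, in counterclockwise order.

\emph{First figure.} Put $t=a/12$. Let $m_i$ be the midpoint of $v_0v_i$ for $i=1,2$, and let $o$ be the centroid. Cut along $v_2m_1$, then along $m_1m_2$, and then along $m_2o$ and $v_1o$, turning each piece as needed before it is cut. We obtain the triangle $v_0m_1m_2$, of area $3t$, and four triangles around $o$:
\[
om_1v_1,\quad ov_1v_2,\quad ov_2m_2,\quad om_2m_1,
\qquad\text{of areas}\quad 2t,\ 4t,\ 2t,\ t.
\]
These four have their bases on the line $v_2m_1$. The same procedure with the indices $1$ and $2$ exchanged gives the same five triangles, but now the four have their bases on the line $v_1m_2$.

All areas are integer multiples of $t$, so the cuts contribute nothing. In both procedures, every piece that was turned has area a multiple of $3t$. To pass from the first result to the second, we turn $v_0m_1m_2$ by some amount. We also turn the four triangles by amounts that are alternately $-1$ and $+1$ modulo $3$.

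Going around this loop of moves gives $k\rho(t)=0$, where $k$ is an integer independent of $t$ and
\[
k\equiv\pm(-2+4-2+1)\not\equiv0\pmod 3.
\]
So $\rho(kt)=0$ for all small $t>0$, with $k\neq0$. Hence $\rho=0$.

\emph{Second figure.} Now let $o$ be any interior point. Let $x,y,z$ be the areas of $ov_1v_2$, $ov_2v_0$, $ov_0v_1$. The line $v_0o$ divides $ov_1v_2$ into areas
\[
x'=\frac{xz}{y+z},\qquad x''=\frac{xy}{y+z}.
\]
Cut $\Delta$ along this line, cut the two halves along $v_1o$ and $v_2o$, and merge the two parts of $ov_1v_2$. This changes $V$ by
\begin{align*}
\Phi(x,y,z)&=\Lambda(z+x',y+x'')+\Lambda(x',z)+\Lambda(y,x'')-\Lambda(x',x'')\\
&=\Lambda(z,y)+\Lambda\Bigl(y+z,\ x\,\frac{y-z}{y+z}\Bigr).
\end{align*}
Starting from $v_1$ leads to the same three triangles, so $\Phi(x,y,z)=\Phi(y,z,x)$. For $y=z$ this reads
\[
0=\Lambda(x,z)+\Lambda\Bigl(x+z,\ \frac{2z^2}{x+z}-z\Bigr)=2\Lambda\Bigl(x+z,\ \frac{z^2}{x+z}\Bigr).
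\]
Every pair of small numbers $p>q>0$ has the form $\bigl(x+z,\,z^2/(x+z)\bigr)$. So $2\Lambda=0$, and hence $\Lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Since $\Lambda=0$, the function $\psi_\lambda$ is a primitive of $\gamma_\lambda$. It is unique up to an additive function, and Lemma \ref{diss} holds for every choice. We normalize these choices by the scaling trick.

Fix $\psi_{1/2}$. By \eqref{scale}, the function
\[
N_\lambda(x)=\psi_\lambda(x)+\psi_{1/2}(\lambda x)-\psi_{1/2}(x)-\psi_\lambda(x/2)
\]
is additive. Adding an additive function $\chi$ to $\psi_\lambda$ changes $N_\lambda(x)$ by $\chi(x)-\chi(x/2)=\chi(x/2)$. So exactly one choice of $\psi_\lambda$ has $N_\lambda=0$, and we make this choice. The function $\psi_\lambda(x)+\psi_{\lambda'}(\lambda x)$ is a primitive of $\gamma_{\lambda\lambda'}$ that satisfies the same normalization. Hence
\begin{equation}\label{psi}
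\psi_{\lambda\lambda'}(x)=\psi_\lambda(x)+\psi_{\lambda'}(\lambda x).
\end{equation}

For $\mu'\leq\mu$ in $\cM$, choose a dissection $\cD$ on whose pieces both volumes are uniform. Put $a_e=|e^*\mu|$, $\lambda_e=|e^*\mu'|/a_e$, and
\[
I(\mu,\mu')=J_\cD(\mu,\mu')+\sum_{e\in\cD}\psi_{\lambda_e}(a_e).
\]
By Lemma \ref{diss}, this is unchanged when a piece is subdivided or turned. So it does not depend on $\cD$. By \eqref{add} and \eqref{psi},
\[
I(\mu,\mu')+I(\mu',\mu'')=I(\mu,\mu'').
\]
Any two elements of $\cM$ have a common lower bound. Therefore there is a function $K\colon\cM\to A$ with $I(\mu,\mu')=K(\mu')-K(\mu)$.

Let $f\in P(\Delta)$. Choose $\cD$ so that $f$ is affine on its pieces and $f^*\mu$, $f^*\mu'$ are uniform on them. Applying \eqref{chain} to the dissection $\{fe: e\in\cD\}$ gives
\[
I(\mu,\mu')=J_f(\mu,\mu')+I(f^*\mu,f^*\mu').
\]
By the definition of $J_f$, this says that
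\[
\hat\theta(f)=\Theta(f\colon f^*\mu\to\mu)-K(\mu)+K(f^*\mu)
\]
takes the same value for $\mu$ and $\mu'$. So it is independent of $\mu\in\cM$. Since $\Theta$ is additive, $\hat\theta$ is a homomorphism on $P(\Delta)$. If $f^*\mu=\mu$, then $\hat\theta(f)=\theta_\mu(f)$. Take $\mu=\vol|_\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $f\in\PL_c(U,\vol)$ is a product of commutators in $\PL_c(U)$. If $n=2$, suppose also that $\Cal(f)=0$. All the factors are supported in one simplex $\Delta\subset U$. By Theorem \ref{ext}, every homomorphism $\PL_c(U,\vol)\to\bQ/\bZ$ vanishes on $f$. So $f$ lies in the commutator subgroup of $\PL_c(U,\vol)$. Together with (A) and \eqref{calshear}, this proves (1). It also proves injectivity in (2).

By Lemma \ref{moser}, $\PL_c(U)$ is generated by $\PL_c(U,\vol)$ and glides. By (C), a join $S^{n-2}\star[0,1]$ in $U$ extends to a join $S^{n-2}\star[-1,2]$. So every glide lies in a homomorphic image of the perfect group $\PL_c(\bR)$. This gives surjectivity in (2).
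\end{proof}

\subsection{Simplicity on arbitrary surfaces}
The passage from the disc to a general surface follows the classical lines of \cite{Eps} and \cite{Ban}. Here a \emph{disc} is the interior $E$ of a closed PL disc in $\Sigma$. Put $G_E=\PL_c(E,\mu)$, and let $K_E$ be the kernel of $\Cal$ on $G_E$. By Theorem \ref{main}, $K_E=[G_E,G_E]$.

The group $K_E$ is perfect. Indeed, given $f,g\in G_E$, choose $f',g'\in G_E$ with the same Calabi invariants as $f,g$, supported in two disjoint discs away from the supports of $f$ and $g$. Then $[f,g]=[ff'^{-1},gg'^{-1}]\in[K_E,K_E]$.

\begin{proof}[Proof of Theorem \ref{simple}]
Let $K$ be $\Ham(\Sigma)$ if $\Sigma$ is closed, and the kernel of $\Cal$ if $\Sigma$ is open. For $\delta>0$, let $K_\delta$ be the normal subgroup of $\Ham(\Sigma)$ generated by the $K_E$ with $\mu(E)<\delta$. We first show that $K_\delta=K$.

Each such disc $E$ gives a homomorphism
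\[
\iota\colon\bR=G_E/K_E\to\Ham(\Sigma)/K_\delta.
\]
It is the same for nested discs. Since $\Sigma$ is connected, it is the same for all of them. By Lemma \ref{frag}, applied to a large compact subsurface, $\iota$ is onto. If $\Sigma$ is open, then $\Cal\circ\iota$ is the identity, so $K_\delta=K$.

Suppose $\Sigma$ is closed, of area $m$. Inside a disc $E$ with $\mu(E)<\delta$, take an annulus that encloses area $a$, and a shear $s_p$ on it. Let $\Sigma'$ be the complement of a small closed disc in the enclosed region. The core of the annulus bounds in $\Sigma'$, so $s_p\in\Ham(\Sigma')$. By \eqref{calshear}, the Calabi invariants of $s_p$ in $E$ and in $\Sigma'$ are
\[
\int(a+r)\,p(r)\,dr\qquad\text{and}\qquad-\int(m-a-r)\,p(r)\,dr .
\]
By the open case, $\iota$ sends both numbers to the class of $s_p$. Their difference is $m\int p$, which can be any real number. So $\iota=0$, and again $K_\delta=K$.

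Now let $L$ be a nontrivial normal subgroup of $K$, and let $g\in L$ be nontrivial. Choose a disc $E$ whose closure is disjoint from its image under $g$. For $f,f'\in K_E$ we have $[[f,g],f']=[f,f']$. Hence $L$ contains $[K_E,K_E]=K_E$.

Put $\delta=\mu(E)$, and let $E'$ be any disc with $\mu(E')<\delta$. By (C) and Lemma \ref{moser}, there is $k\in\PL_c(\Sigma,\mu)$, isotopic to the identity with compact support, such that $k(E')\subset E$. The fluxes of shears in annuli disjoint from $E$ generate $H^1_c(\Sigma;\bR)\cong H_1(\Sigma;\bR)$. Composing $k$ with such shears, we may assume that its flux is zero. If $\Sigma$ is open, we also compose with a map supported in a disc disjoint from $E$, to make $\Cal(k)=0$.

Then $k\in K$, and $K_{E'}\subset k^{-1}K_Ek\subset L$. So $L$ contains $K_\delta=K$.
\end{proof}

\end{document}
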